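\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{On the Size of Distance Preservers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\em distance preserver} for $p$ pairs of vertices in a weighted graph is a
subgraph in which each of these pairs keeps its distance. We show that in an
undirected or acyclic $n$-vertex graph with weights in $\{1,\dots,W\}$, any $p$
pairs have a preserver with $O(n+(np)^{2/3}\log^{8/3}(nW))$ edges. For
polynomially bounded integer weights this matches the lower bound of
Coppersmith and Elkin up to a polylogarithmic factor. For $p=n$ it lowers the
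exponent from $3/2$ to the optimal $4/3$.

We also improve the bounds for general directed graphs, and for acyclic graphs
with arbitrary real weights.
\end{abstract}

\section{Introduction}
How many edges can a few shortest paths use? Let $G$ be an $n$-vertex graph with
positive edge weights, and let $p$ pairs of its vertices be given. A subgraph in
which every given pair has the same distance as in $G$ is called a {\em distance
preserver}. Call a path a {\em geodesic} if it is the {\em unique} shortest path
between its ends. Since ties can always be broken, the worst-case size of a
preserver is the largest number of edges in a union of $p$ geodesics.

Coppersmith and Elkin \cite{CE} posed this extremal problem and showed that for
undirected graphs the answer lies between
\begin{equation}\label{eq:gap}
\Omega\big(n+(np)^{2/3}\big)\qquad\text{and}\qquad
O\big(n+\min\{\sqrt n\,p,\ n\sqrt p\}\big).
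\end{equation}
Their lower bound comes from points and lines in the Euclidean plane, where it is
optimal by the Szemer\'edi--Trotter theorem \cite{ST}. Their upper bound uses
only the {\em consistency} of geodesics: two of them that share two vertices
agree between these vertices. Consistency can give no more. For instance, the
lines of a finite projective plane, each ordered arbitrarily, form $n$
consistent paths with $\Theta(n^{3/2})$ edges. The question, then, is whether
geodesics in an arbitrary graph behave like real lines or like lines over a
finite field. We show that they behave like real lines, as long as the weights
are integers with $n^{o(1)}$ bits.

\subsection{Main Results and Earlier Work}
Let $U(n,p,W)$ be the least $m$ such that in every undirected graph with at most
$n$ vertices and weights in $\{1,\dots,W\}$, every set of at most $p$ pairs has a
preserver with at most $m$ edges. Define $A(n,p,W)$ and $D(n,p,W)$ likewise for
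directed acyclic graphs and for all directed graphs. We omit $W$ when arbitrary
positive real weights are allowed. Our main result (Theorem~\ref{thm:main}) is
\[U(n,p,W),\ A(n,p,W)=O\big(n+(np)^{2/3}\log^{8/3}(nW)\big).\]
The lower bound in \eqref{eq:gap} already holds with $W=n^4$. So for polynomially
bounded integer weights the gap in \eqref{eq:gap} is closed, up to a
polylogarithmic factor, for all $n$ and $p$.

For arbitrary real weights we do not close the gap. We do obtain
(Theorem~\ref{thm:real})
\[A(n,p)=O\big(n+n^{4/5}p^{3/5}\big),\]
which improves on the upper bound in \eqref{eq:gap} for $n^{3/4}\ll p\ll n^2$. For
general directed graphs we deduce (Theorem~\ref{thm:directed})
\[D(n,p,W)=O\big(n+(np)^{3/4}\log^2(nW)\big),\qquad
D(n,p)=O\big(n+n^{5/6}p^{2/3}\big).\]

We know of no earlier improvement of \eqref{eq:gap} for weighted undirected or
acyclic graphs, even with polynomially bounded weights. The closest result is due
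to Bodwin and Vassilevska Williams \cite{BV}, who proved the bound
$O((np)^{2/3}+np^{1/3})$ for {\em unweighted} undirected graphs by a careful
choice among tied shortest paths. Our bound improves on theirs too, when
$n^{1/2+\varepsilon}\le p\le n^{1-\varepsilon}$. For weighted directed graphs the
best bounds known to us are $O(n\sqrt p)$ \cite{CE} and $O(n+n^{2/3}p)$
\cite{Bo2}. Hoppenworth, Xu and Xu \cite{HXX} obtained
$\tilde O(n+n^{5/6}p^{2/3})$ for unweighted directed graphs. They also found a
reduction from directed to undirected graphs, which we adapt in
Section~\ref{sec:directed}.

Our starting point is the notion of a {\em signature}, which Cizma and Linial
\cite{CL}, building on Graham, Yao and Yao \cite{GYY}, used to count systems of
unique shortest paths. The signature of a collection of triangle inequalities is
the sum of their coefficient vectors. Two collections with the same signature
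have the same total slack in every metric. In \cite{CL} this shows that if one
collection is tight then so is the other, and it follows that few consistent
systems consist of geodesics. Related rerouting obstructions appear in Bodwin's
characterization of unique shortest paths \cite{Bo1}.

We use the principle quantitatively. A cycle whose edges lie on geodesics gives
two collections with the same signature, and comparing their slacks shows that two
disjoint edges of the cycle {\em cross}, in a metric sense defined below. Two
geodesics that run side by side cross only a few times. We can then follow
Sz\'ekely's proof \cite{Sz} of the Szemer\'edi--Trotter theorem, which rests on the
crossing lemma \cite{ACNS,Le}. The existence of short cycles takes the place of
Euler's formula.

\section{Geodesics and Signatures}
Graphs are simple, $n\ge2$, logarithms are binary, and $d$ denotes distance. An
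{\em arc} $uv$ is an edge directed from its {\em tail} $u$ to its {\em head} $v$.
Every subpath of a geodesic is a geodesic, and a preserver must contain every
geodesic that joins one of its pairs. We use the following known bounds.

\begin{proposition}[\cite{CE}]\label{prop:CE}
$U(n,p)=O(n+\sqrt n\,p)$ and $D(n,p)=O(n\sqrt p)$.
\end{proposition}

Two standard reductions are needed, and we record what they do to the weights.

\begin{observation}\label{obs:ties}
Weights in $\{1,\dots,W\}$ can be replaced by weights in $\{1,\dots,4n^5W\}$ under
which all shortest paths are unique and are also shortest for the original
weights.
\end{observation}
\begin{proof}
Replace $w(e)$ by $2n^5w(e)+\omega(e)$, where the $\omega(e)$ are independent and
uniform in $\{1,\dots,2n^4\}$. Every path has $\omega$-weight below $2n^5$, so
$\omega$ only breaks ties. By the isolation lemma \cite{MVV}, a family of subsets
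of an $M$-element set has a unique lightest member with probability at least
$1-M/N$, when the elements get independent uniform weights in $\{1,\dots,N\}$.
Thus a tie survives for a given pair with probability at most $1/(2n^2)$, and
there are at most $n^2$ pairs.
\end{proof}
With real weights, a small generic perturbation serves the same purpose.

\begin{observation}\label{obs:dag}
$A(n,p,W)\le U(n,p,n^2W)$ and $A(n,p)\le U(n,p)$.
\end{observation}
\begin{proof}
Number the vertices in topological order and let $W$ bound the weights. Add
$(j-i)nW$ to the weight of each arc $ij$, and forget the directions. A directed
path from $s$ to $t$ gains exactly $(t-s)nW$. Any other path between them gains at
least $2nW$ more. So whenever $t$ was reachable from $s$, the shortest paths
between them are unchanged. The other pairs need no edges.
\end{proof}

In the rest of this section and in the next one, $G$ is connected and undirected.
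Let $\mathbf 1_{ab}=\mathbf 1_{ba}$ be the unit vector indexed by the pair of
vertices $\{a,b\}$, and put $\mathbf 1_{aa}=0$. As in \cite{CL}, write
\[\Delta_{a,b;c}=\mathbf 1_{ac}+\mathbf 1_{cb}-\mathbf 1_{ab},\]
so that the triangle inequality reads $\langle\Delta_{a,b;c},d\rangle\ge0$.

\begin{definition}
Let $P$ be a geodesic directed from $s$ to $t$, and let $e=uv$ be an arc. The
{\em signature} and the {\em slack} of $e$ with respect to $P$ are
\[\sigma(P,e)=\Delta_{s,v;u}+\Delta_{u,t;v},\qquad
r_P(e)=\langle\sigma(P,e),d\rangle.\]
The {\em potential} of $P$ is the function $\varphi_P(v)=d(s,v)-d(v,t)$.
\end{definition}
The slack is non-negative, it vanishes on the arcs of $P$, and
\begin{equation}\label{eq:slack}
r_P(uv)=2d(u,v)-\big(\varphi_P(v)-\varphi_P(u)\big).
\end{equation}
Uniqueness of shortest paths enters through the next observation.

\begin{observation}\label{obs:positive}
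Let $e\ne f$ be arcs of directed geodesics $P$ and $Q$, respectively. If they have
the same tail or the same head, then $r_P(f)>0$.
\end{observation}
\begin{proof}
Let $f=uv$, so that $w(f)=d(u,v)$, and let $P$ run from $s$ to $t$. Suppose that
$u$ is the common tail and $r_P(f)=0$. Then $w(f)+d(v,t)=d(u,t)$, so some shortest
path from $u$ to $t$ starts with $f$. But the only such path starts with $e$. The
case of a common head is symmetric.
\end{proof}

\section{Crossings}
Put $h=\lceil\log n\rceil$. Let $P,Q$ be directed geodesics and let
$\psi=\varphi_P-\varphi_Q$. By \eqref{eq:slack}, every arc $uv$ satisfies
\begin{equation}\label{eq:psi}
\psi(v)-\psi(u)=r_Q(uv)-r_P(uv).
\end{equation}
In particular, $\psi$ is non-decreasing along $P$ and non-increasing along $Q$.

\begin{definition}
For an arc $e=uv$ of $P$ and an arc $f=u'v'$ of $Q$, let
\[g(e,f)=\psi(u)-\psi(u'),\qquad \delta(e,f)=r_Q(e)+r_P(f).\]
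We say that $e$ and $f$ {\em cross} (as arcs of $P$ and $Q$) if
$|g(e,f)|<4h\,\delta(e,f)$.
\end{definition}
Both quantities are unchanged when $(P,e)$ and $(Q,f)$ are exchanged. One may
think of $g$ as a signed gap between two travelers, one on each path. It grows by
$\delta$ when they traverse $e$ and $f$, and a crossing is a step that is not
negligible compared to the current gap. Such steps are rare.

\begin{lemma}\label{lem:few}
Let the weights lie in $\{1,\dots,W\}$. Let $e_1,\dots,e_k$ be distinct arcs in
this order along $P$, and $f_1,\dots,f_k$ distinct arcs in this order along $Q$.
If $e_i$ crosses $f_i$ for every $i$, then $k\le1+8h\log(8nW)$.
\end{lemma}
\begin{proof}
The numbers $g_i=g(e_i,f_i)$ are integers with $|g_i|\le4nW$. By \eqref{eq:psi},
\[g_{i+1}\ge g_i+\delta(e_i,f_i)>g_i+\frac{|g_i|}{4h}.\]
So at most one of them is zero, and for each $0\le j\le\log(4nW)$ and each sign, at
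most $4h$ of them have that sign and satisfy $2^j\le|g_i|<2^{j+1}$.
\end{proof}

On the other hand, short cycles force crossings. A cycle of arcs is {\em
alternating} if each of its vertices is either the tail of both incident arcs or
the head of both. Its length is even and at least $4$.

\begin{lemma}\label{lem:cycle}
Let $e_1,\dots,e_k$ be an alternating cycle with $k\le2h$, where each $e_a$ is an
arc of a directed geodesic $P_a$. Then some two vertex-disjoint arcs $e_a,e_b$
cross, as arcs of $P_a$ and $P_b$.
\end{lemma}
\begin{proof}
We claim that
\begin{equation}\label{eq:signature}
\sum_{a+b\text{ even}}\sigma(P_a,e_b)=\sum_{a+b\text{ odd}}\sigma(P_a,e_b).
\end{equation}
Let $P_a$ run from $s_a$ to $t_a$ and let $e_b=u_bv_b$. Then
\[\sigma(P_a,e_b)=2\cdot\mathbf 1_{u_bv_b}
+(\mathbf 1_{s_au_b}-\mathbf 1_{s_av_b})+(\mathbf 1_{v_bt_a}-\mathbf 1_{u_bt_a}).\]
Multiply by $(-1)^{a+b}$ and sum. The first term cancels in the sum over $a$, as
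$k$ is even. The others cancel in the sum over $b$, because the even arcs have the
same tails and the same heads as the odd arcs. This proves \eqref{eq:signature}.

Write $r_{ab}=r_{P_a}(e_b)$, and recall that $r_{aa}=0$. Let $S_1$ be the sum of
$r_{ab}$ over the ordered pairs for which $e_a,e_b$ are consecutive on the cycle,
and let $S_2$ be the sum over those for which they are disjoint. Take the inner
product of \eqref{eq:signature} with $d$. The left side is at most $S_2$ and the
right side is at least $S_1$. Together with Observation~\ref{obs:positive} this
gives
\[0<S_1\le S_2.\]
Put $\rho_a=\sum_b r_{ab}$, so that $\sum_a\rho_a=S_1+S_2\le2S_2$. Summing
\eqref{eq:psi} along the cycle from $u_a$ to $u_b$ shows that
$|g(e_a,e_b)|\le\rho_a+\rho_b$. Each arc is disjoint from $k-3$ others. Hence,
summing over unordered pairs of disjoint arcs,
\[\sum|g(e_a,e_b)|\le(k-3)\sum_a\rho_a<4hS_2=4h\sum\delta(e_a,e_b).\]
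So at least one of these pairs crosses.
\end{proof}

\section{Undirected and Acyclic Graphs}
We can now state the main result.

\begin{theorem}\label{thm:main}
Both $U(n,p,W)$ and $A(n,p,W)$ are
\[O\big(n+(np)^{2/3}\log^{8/3}(nW)\big).\]
If $W\ge n^4$ and $1\le p\le n^2$, then both are $\Omega\big(n+(np)^{2/3}\big)$.
\end{theorem}

Lemma~\ref{lem:few} counts only crossings that occur in the same order on both
paths. To combine it with Lemma~\ref{lem:cycle}, we must direct the geodesics so
that nearby ones run the same way. This becomes possible after some thinning.

\subsection{Ladders}
Fix $p$ geodesics in a connected undirected graph with at most $n$ vertices and
weights in $\{1,\dots,W\}$. Assign to each edge of their union one geodesic that
contains it, its {\em owner}. Split the edges into classes according to the power
of two $x$ with $x\le w(e)<2x$. Within a class, number the edges of each owner in
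their order along it, and split the class according to this number modulo
$48h+1$. This partitions the union into $O(\log^2(nW))$ parts.

Fix one part $F$, with its value of $x$, and let $R=4hx$. Choose an endpoint
$\hat e$ of each $e\in F$ and write $d(e,f)=d(\hat e,\hat f)$. Two edges of $F$ with
the same owner are separated on it by at least $48h$ edges of weight at least $x$.
Therefore
\begin{equation}\label{eq:far}
d(e,f)\ge12R\quad\text{for distinct $e,f\in F$ with the same owner.}
\end{equation}
A {\em rung} is a pair of distinct edges $e,f\in F$ with $d(e,f)\le R$. By
\eqref{eq:far} their owners $P,Q$ are different, and we speak of a rung between $P$
and $Q$.

\begin{lemma}\label{lem:ladder}
No edge belongs to two rungs between $P$ and $Q$. The order of these rungs along
$Q$ is either their order along $P$ or its reverse.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:far}. For the second it suffices to show
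that if $(e,f),(e',f'),(e'',f'')$ are rungs and $e'$ lies between $e$ and $e''$ on
$P$, then $f'$ lies between $f$ and $f''$ on $Q$. Otherwise we may assume by
symmetry that $f''$ lies between $f$ and $f'$. Then
\[d(e,e')+d(e',e'')=d(e,e'')\le d(f,f'')+2R\le d(f,f')+2R\le d(e,e')+4R,\]
contrary to \eqref{eq:far}.
\end{proof}

A rung is {\em inner} if it is neither first nor last among the rungs between its
two owners. If $P$ and $Q$ have an inner rung, we call a choice of directions for
$P$ and $Q$ {\em compatible} if the rungs occur in the same order on both. There
are two compatible choices, and they differ by reversing both paths.

\begin{lemma}\label{lem:three}
Suppose that every two of the edges $e_1,e_2,e_3$ form an inner rung, and direct
their owners $P_1,P_2,P_3$. If $P_1$ is compatible with $P_2$ and with $P_3$, then
$P_2$ is compatible with $P_3$.
\end{lemma}
\begin{proof}
Suppose not. Let $P_a^-$ and $P_a^+$ be the halves of $P_a$ before and after $e_a$,
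and arrange the six halves cyclically as
\[(H_0,\dots,H_5)=(P_1^+,\,P_2^+,\,P_3^-,\,P_1^-,\,P_2^-,\,P_3^+).\]
With indices modulo $6$, the halves $H_j$ and $H_{j+3}$ belong to the same path.
Since the three given rungs are inner, for every $j$ there is a rung with one edge
on $H_j$ and the other on $H_{j+1}$. Let $y_j$ be its edge on $H_j$, and put
$\ell_j=d(e_1,y_j)$.

If $f$ is either edge of this rung and $P_a$ is its owner, then $d(f,y_j)\le R$ and
$d(e_a,e_1)\le R$, so that $|d(e_a,f)-\ell_j|\le2R$. In particular $\ell_j\ge10R$, by
\eqref{eq:far}. Distances add up along a geodesic. Rungs $j$ and $j+1$ both have an
edge on $H_{j+1}$, and hence
\[d(y_j,y_{j+1})\le|\ell_j-\ell_{j+1}|+6R.\]
Rungs $j-1$ and $j+1$ have edges on $H_{j-1}$ and $H_{j+2}$, which are opposite
halves of one path, and hence
\[d(y_{j-1},y_{j+1})\ge\ell_{j-1}+\ell_{j+1}-6R.\]
Choose $j$ with $\ell_j$ smallest. The triangle inequality through $y_j$ gives
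\[\ell_{j-1}+\ell_{j+1}-6R\le(\ell_{j-1}-\ell_j)+(\ell_{j+1}-\ell_j)+12R.\]
So $\ell_j\le9R$, a contradiction.
\end{proof}

\subsection{A Crossing Lemma}
\begin{definition}
A {\em conflict} is a rung with vertex-disjoint edges that either is not inner, or
is inner and crosses under at least one of the two compatible choices of
directions. Here each edge is regarded as an arc of its directed owner.
\end{definition}
Let $X$ be the number of conflicts in $F$. Two paths have at most two rungs that are
not inner. By Lemma~\ref{lem:ladder}, we may apply Lemma~\ref{lem:few} to each of
their compatible choices of directions. Consequently,
\begin{equation}\label{eq:X}
X=O\big(p^2\log^2(nW)\big).
\end{equation}
We now bound $X$ from below. Rungs, inner rungs and conflicts are always defined
with respect to the whole of $F$, also when we pass to a subgraph.

\begin{lemma}\label{lem:sparse}
A subgraph of $F$ with $N$ vertices that contains no conflict has at most $40N$
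edges.
\end{lemma}
\begin{proof}
We use twice the fact that a non-empty graph with at least $c>0$ times as many
edges as vertices has a subgraph of minimum degree greater than $c$.

If the claim fails, pass to a subgraph of minimum degree at least $40$. Let $B_j$ be
the set of its vertices within $j$ edges of some fixed vertex. As $2^h\ge n$, there
is a $j<h$ with $|B_{j+1}|\le2|B_j|$. The set $B=B_{j+1}$ then spans at least
$20|B_j|\ge10|B|$ edges. Any two vertices of $B$ are at distance at most
$2h\cdot2x=R$. So any two of these edges form a rung, and in particular their owners
are all different. Since there is no conflict, any two disjoint ones form an inner
rung.

Pick one of these edges, $e_0$, and direct its owner arbitrarily. At least $8|B|$ of
the edges are disjoint from $e_0$. Direct the owner of each of them compatibly with
the owner of $e_0$, and give the edge the direction of its owner. By
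Lemma~\ref{lem:three}, any two disjoint arcs so obtained have compatible owners.

A random partition shows that $B$ can be split into two sets with at least $2|B|$ of
these arcs going from the first to the second. Among those arcs we find a subgraph
of minimum degree at least $3$. It has a cycle of length at most $2h$, for otherwise
it would have at least $1+3(2^h-1)>n$ vertices. This cycle is alternating. By
Lemma~\ref{lem:cycle} two disjoint arcs on it cross, and they form a conflict.
\end{proof}

The usual sampling proof of the crossing lemma now applies.

\begin{lemma}\label{lem:crossing}
If $|F|\ge80n$, then $X\ge|F|^3/(12800\,n^2)$.
\end{lemma}
\begin{proof}
Keep each vertex independently with probability $q=80n/|F|$. An edge survives with
probability $q^2$. A conflict has four distinct vertices, so it survives with
probability $q^4$. Delete one edge from each surviving conflict, apply
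Lemma~\ref{lem:sparse}, and take expectations:
\[q^2|F|-q^4X\le40qn.\]
Since $q^2|F|=80qn$, we get $X\ge40n/q^3$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the upper bound. By Observation~\ref{obs:dag} it suffices to treat
undirected graphs, and we may treat each component separately. If $p\le\sqrt n$,
Proposition~\ref{prop:CE} gives $O(n)$ edges. So let $p>\sqrt n$, in which case
$n\le(np)^{2/3}$. By Observation~\ref{obs:ties} we may assume that every pair is
joined by a geodesic. Both observations change $\log(nW)$ only by a constant factor.

The union of these geodesics is a preserver. By \eqref{eq:X} and
Lemma~\ref{lem:crossing}, each of its $O(\log^2(nW))$ parts satisfies
\[|F|=O\big(n+(n^2X)^{1/3}\big)=O\big((np)^{2/3}\log^{2/3}(nW)\big),\]
and the upper bound follows.

The lower bound is that of \cite{CE}. To see that small integer weights suffice, we
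realize it on Elekes' grid \cite{El}. For $p<3\sqrt n$ a single path will do, and by
monotonicity we may assume that $p\le n^2/8$. Put
\[k=\big\lfloor\tfrac12(p^2/n)^{1/3}\big\rfloor,\qquad
\ell=\big\lfloor\tfrac12(n^2/p)^{1/3}\big\rfloor.\]
The vertices are the integer points $(x,y)$ with $0\le x\le\ell$ and $0\le y<2k\ell$.
There are at most $4k\ell^2\le n$ of them. For $0\le a<k$, join $(x,y)$ to $(x+1,y+a)$
by an arc of weight $1+a^2\le n^2$. By strict convexity, each line $y=ax+b$ with
integers $0\le a<k$ and $0\le b<k\ell$ is a geodesic. These $k^2\ell\le p$ paths share
no arc, so together they have $k^2\ell^2=\Omega((np)^{2/3})$ arcs.
Observation~\ref{obs:dag} carries the example over to undirected graphs with weights
at most $n^4$.
\end{proof}

\section{Real Weights}
Lemma~\ref{lem:few} is of no use when the weights are arbitrary. In an acyclic graph,
cycles of length four offer a substitute, since they allow two paths to be rerouted
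exactly.

\begin{theorem}\label{thm:real}
$A(n,p)=O\big(n+n^{4/5}p^{3/5}\big)$.
\end{theorem}
\begin{proof}
For $p\le n^{3/4}$ this follows from Proposition~\ref{prop:CE} and
Observation~\ref{obs:dag}, so let $p>n^{3/4}$. We bound the union of $p$ geodesics,
and again assign an owner to each arc. We may assume that $n$ is a power of two. For
$b=2,4,\dots,n$, cut a topological order into $n/b$ blocks of size $b$. Associate
with each block the bipartite graph of those arcs of the union that lead from its
first half to its second half. Let $m_b$ be the total number of arcs in these $n/b$
graphs. The union has $\sum_b m_b$ arcs. A path has at most one arc in each of the
graphs, so $m_b\le pn/b$.

We claim that for fixed $b$ these graphs have at most $p^2$ four-cycles in total. Name
the vertices of such a cycle so that
\[w(uv)+w(u'v')\ge w(uv')+w(u'v),\]
and charge it to the pair formed by the owners $P$ of $uv$ and $Q$ of $u'v'$. The pair
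and the block determine the cycle. Suppose that $\{P,Q\}$ is charged in two blocks. In
both blocks replace $uv,u'v'$ by $uv',u'v$. This exchanges the portions of $P$ and $Q$
between the blocks. We obtain two new paths with the same ends as $P$ and $Q$ and no
larger total weight, contrary to uniqueness. This proves the claim.

A graph with $b$ vertices and $Y$ four-cycles has $O(b^{3/2}+bY^{1/4})$ edges, by the
standard count of paths of length two and the Cauchy--Schwarz inequality. Summing over
the blocks with H\"older's inequality, we get
\[m_b=O\Big(\min\big\{pn/b,\ \ nb^{1/2}+n^{3/4}p^{1/2}b^{1/4}\big\}\Big).\]
The term $pn/b$ meets the other two at $b=p^{2/3}$ and at $b=n^{1/5}p^{2/5}$,
respectively. Summing the geometric series gives
$\sum_b m_b=O(np^{1/3}+n^{4/5}p^{3/5})$. The second term dominates, since $p>n^{3/4}$.
\end{proof}

\section{Directed Graphs}\label{sec:directed}
The bounds for acyclic graphs have consequences for all directed graphs.

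\begin{theorem}\label{thm:directed}
We have
\[D(n,p,W)=O\big(n+(np)^{3/4}\log^2(nW)\big)\quad\text{and}\quad
D(n,p)=O\big(n+n^{5/6}p^{2/3}\big).\]
\end{theorem}
The following lemma is a version of the reduction of Hoppenworth, Xu and Xu
\cite{HXX}. We include a proof because we need control over the weights.

\begin{lemma}\label{lem:reduction}
Suppose that the union of $p$ geodesics in an $n$-vertex directed graph $G$ has
$m\ge4n$ arcs. Then for some $m/(2p)\le\ell\le n$ there is an $\ell$-vertex acyclic
graph, whose weights are distances in $G$, in which a union of at most $p$ geodesics has
at least $\ell m/(4n)-p$ arcs.
\end{lemma}
\begin{proof}
Call a vertex {\em heavy} if its out-degree in the union is at least $m/(2n)$. At least
$m/2$ arcs have a heavy tail, so one of the geodesics, $P$, has $\ell\ge m/(2p)$ heavy
vertices. Let $Z$ be the set of these vertices, ordered along $P$.

For each given geodesic $Q$, list the vertices of $Z$ in the order in which $Q$ visits
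them. Each step in this list goes forward or backward in the order of $Z$. Call a vertex
of the list a {\em peak} if it is the last one or starts a backward step. If $Q$ visits
$u$ and later $v>u$, then it coincides with $P$ from $u$ to $v$, so $u$ is not a peak.
Hence the peaks of $Q$ form a decreasing sequence. Join every two consecutive peaks
$u,v$ of every $Q$ by an arc of weight $d(u,v)$. This defines an acyclic graph $G'$ on
$Z$, in which the peaks of $Q$ form a path $Q'$.

Each $Q'$ is a geodesic of $G'$. Indeed, a path of $G'$ with the same ends and no larger
weight expands into a shortest walk in $G$, which must be the corresponding subpath of
$Q$. The expansion of a single arc starts with a backward step and has no other backward
step. So the vertices of this path are precisely the peaks of $Q$.

It remains to count arcs. At least $\ell(m/(2n)-1)\ge\ell m/(4n)$ arcs of the union have
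their tail in $Z$ and are not on $P$. Let $e$ be one of them, with tail $u$, and choose a
given geodesic $Q$ through $e$. Then $u$ is a peak of $Q$. It is the last peak for at most
$p$ of the arcs $e$. Otherwise $u$ starts an arc of $Q'$ whose expansion starts with $e$.
Expansions are unique, so different arcs $e$ give different arcs of $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
For $p\ge n$ both bounds follow from Proposition~\ref{prop:CE}. Let $p<n$, break ties,
and suppose that the union of the $p$ geodesics has $m\ge4n$ arcs. For integer weights,
Lemma~\ref{lem:reduction} and Theorem~\ref{thm:main} give
\[\ell m/n=O\big(\ell+p+(\ell p)^{2/3}\log^{8/3}(nW)\big).\]
Recall that $\ell\ge m/(2p)$. According to which term on the right is largest, we get
$m=O(n)$, or $m=O(\sqrt n\,p)$, or $m^4=O(n^3p^3\log^8(nW))$. For real weights we use
Theorem~\ref{thm:real} instead. The last term is then $\ell^{4/5}p^{3/5}$, and the last
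case becomes $m^6=O(n^5p^4)$. Finally,
$\sqrt n\,p\le(np)^{3/4}\le n^{5/6}p^{2/3}$, since $p<n$.
\end{proof}

\section{Open Questions}
\begin{itemize}
\item Is $U(n,p)=O(n+(np)^{2/3})$ for arbitrary real weights? By
Theorem~\ref{thm:main}, a system of geodesics that exceeds this bound by a factor
$n^\varepsilon$ can be realized with integer weights only if some weight has
$n^{\Omega(\varepsilon)}$ bits. We do not know whether even Theorem~\ref{thm:real}
extends to undirected graphs.
\item Can the polylogarithmic factor be removed when the weights are polynomially
bounded?
\item In a directed graph two geodesics can meet many times in opposite orders, and
Lemma~\ref{lem:few} does not count such meetings. Does the bound of
Theorem~\ref{thm:main} hold there nevertheless?
\item The lower bound in Theorem~\ref{thm:main} uses weights. What is the true order
of $U(n,p,1)$?
\end{itemize}

\end{document}
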